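\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T^3}
\newcommand{\DD}{\mathbb D}
\newcommand{\Id}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
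\newcommand{\cY}{\mathcal Y}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bn}{\mathbf n}
\newcommand{\bt}{\mathbf t}
\newcommand{\bB}{\mathbf B}
\newcommand{\bk}{\boldsymbol\kappa}
\newcommand{\bp}{\boldsymbol\varphi}
\newcommand{\fa}{\mathfrak a}
\newcommand{\tQ}{\widetilde Q}
\newcommand{\hD}{\widehat{\mathcal D}}

\begin{document}

\title{Disclination lines and backflow\\ in the three dimensional Beris--Edwards system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the law of motion of disclination lines from the fully coupled Beris--Edwards system, for Leray type weak solutions and any value of the alignment parameter, as the core size $\eps$ tends to zero. Well-prepared lines move with normal velocity $\bv^\perp+(\alpha\coth\alpha)\bk$ as long as this motion is smooth. Here $\bv$ solves the Navier--Stokes equations, $\bk$ is the curvature, and $\alpha^2$ is an explicit multiple of the limit of $|\log\eps|^2$ divided by the Ericksen number. Thus the backflow disappears in the limit and yet accelerates the defects. At smaller Ericksen numbers, we show that no curved line can move smoothly on the relaxation time scale.
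\end{abstract}

\section{Introduction}

This paper concerns the motion of line defects, or disclinations, in the Beris--Edwards model of nematic liquid crystals \cite{BE}. The unknowns are the velocity $\bu$ of an incompressible fluid and an order parameter $Q$ with values in the space $\mathcal S_0^{(3)}$ of symmetric traceless $3\times3$ matrices. We work on the torus $\TT$, with the Landau--de Gennes energy
\[
E(Q)=\int_{\TT}e(Q)\,dx,\qquad e(Q)=\frac12|\nabla Q|^2+\frac{f_B(Q)}{\eps^2},\qquad
f_B(Q)=\frac a2\tr Q^2-\frac b3\tr Q^3+\frac c4(\tr Q^2)^2+f_0 .
\]
Here $a<0$, $b,c>0$, and $f_0$ is chosen so that $\min f_B=0$. The minimum is attained on
\[
\cN=\Big\{s_+\Big(\bn\otimes\bn-\frac13\Id\Big):\ \bn\in\mathbb S^2\Big\},\qquad s_+=\frac{b+\sqrt{b^2-24ac}}{4c}.
\]
This is a projective plane. A disclination is a line around which $Q$ describes the nontrivial element of $\pi_1(\cN)=\mathbb Z_2$. To leading order its energy per unit length is $e_*\ell$, where
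\[
\ell=|\log\eps|,\qquad e_*=\pi k^2,\qquad k=s_+/\sqrt2 .
\]
In the non-dimensional form explained in Section~\ref{sec:phys}, the system reads
\begin{align}
&\partial_t\bu+\bu\cdot\nabla\bu-\nu\Delta\bu+\nabla P=\delta_\eps\nabla\cdot(\Sigma-\nabla Q\odot\nabla Q),\qquad \nabla\cdot\bu=0,\label{eq:u}\\
&\partial_tQ+\bu\cdot\nabla Q-S(\nabla\bu,Q)=H:=\Delta Q-\eps^{-2}f_B'(Q),\label{eq:Q}
\end{align}
where $f_B'$ is the gradient in $\mathcal S_0^{(3)}$ and, with $D$ and $\Omega$ the symmetric and skew parts of $\nabla\bu$,
\begin{align*}
S(\nabla\bu,Q)&=(\xi D+\Omega)(Q+\tfrac13\Id)+(Q+\tfrac13\Id)(\xi D-\Omega)-2\xi(Q+\tfrac13\Id)\tr(Q\nabla\bu),\\
\Sigma&=QH-HQ-\xi(Q+\tfrac13\Id)H-\xi H(Q+\tfrac13\Id)+2\xi(Q+\tfrac13\Id)\tr(QH).
\end{align*}
The viscosity $\nu>0$ and the alignment parameter $\xi\in\R$ are fixed. The coupling constants $\delta_\eps>0$ are bounded, and $\nu/\delta_\eps$ is the Ericksen number.

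The fluid is often discarded in the study of defects, and Wu, Xu and Zarnescu \cite{WXZ} asked what is lost in doing so. For $\xi=0$ on the two dimensional torus, they showed that the velocity decouples from $Q$ at high Ericksen number, and that the limiting flow can create large gradients of $Q$. We take up their question for topological defects in three dimensions.

The rigorous derivations of the Ericksen--Leslie equations from the Beris--Edwards system in \cite{WZZ,FHM,XZ} assume bounded energy, which excludes disclinations. Static disclination lines were analysed by Canevari \cite{Can}. For the complex Ginzburg--Landau heat flow, without a fluid, vortex filaments move by curvature \cite{Lin,JS,AS,BOS}; see \cite{Peng} for a recent study of transported motion based on an $\R^2$-valued core field. In the plane, Gan, Hu and Lin \cite{GHL} showed that point vortices follow the flow in a simplified model with an averaged velocity. On the physical side, simulations \cite{TDY} and formal calculations \cite{KLM,TS} in two dimensions show that the flow created by a defect, the \emph{backflow}, reduces its drag. We know of no earlier derivation of a motion law for line defects from \eqref{eq:u}--\eqref{eq:Q}.

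Since global regularity is not available, we work with weak solutions.

\begin{definition}
A \emph{weak solution} is a distributional solution of \eqref{eq:u}--\eqref{eq:Q} with
\[
\bu\in C_w([0,\infty);L^2)\cap L^2_{loc}([0,\infty);H^1),\qquad Q\in C_w([0,\infty);H^1)\cap L^2_{loc}([0,\infty);H^2),
\]
such that for every $t>0$
\begin{equation}\label{eq:energy}
\Big[\frac{\|\bu\|_{L^2}^2}{2\delta_\eps}+E(Q)\Big]_0^t+\int_0^t\Big(\frac\nu{\delta_\eps}\|\nabla\bu\|_{L^2}^2+\|H\|_{L^2}^2\Big)dt\le0 .
\end{equation}
\end{definition}

Such solutions exist for every $\xi$ and all data of finite energy, by the Galerkin method; see \cite{ADL}, whose construction simplifies on the torus, and \cite{ZSX} for the whole space.

A \emph{link} is a finite union of disjoint smooth embedded closed curves. Its \emph{meridians} are the small circles centred on it in its normal planes. They are parametrised by their centre and radius. We fix a tubular neighbourhood $\mathcal U$ of $\cN$.

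\begin{definition}\label{def:disc}
A family $Q^\eps\in H^1(\TT)$ \emph{has a disclination along} the link $\Gamma$ if, as $\eps\to0$,
\begin{itemize}
\item[(a)] $\ell^{-1}e(Q^\eps)\,dx\rightharpoonup e_*\cH^1\llcorner\Gamma$ as measures;
\item[(b)] for some $R_0>0$, the set of meridians of radius less than $R_0$ on which $Q^\eps$ fails to be a non-contractible loop in $\mathcal U$ has measure tending to zero.
\end{itemize}
\end{definition}

Every link contained in a ball carries such a family. Indeed, a Seifert surface provides an angle $\vartheta:\TT\setminus\Gamma\to\R/2\pi\mathbb Z$ that is a polar angle near $\Gamma$. One takes $\bn=(\cos\frac\vartheta2,\sin\frac\vartheta2,0)$ and $Q^\eps=\min\{1,\dist(x,\Gamma)/\eps\}\,s_+(\bn\otimes\bn-\frac13\Id)$.

From now on, $\bv$ is a smooth solution of the unforced Navier--Stokes equations with viscosity $\nu$ on $\TT\times[0,T]$, and $(\bu^\eps,Q^\eps)$ are arbitrary weak solutions with $\bu^\eps(0)=\bv(0)$. The dynamics is governed by
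\[
\beta_\eps=\delta_\eps|\log\eps|^2 .
\]

\begin{theorem}\label{thm:main}{\bf [Motion law of disclination lines].}
Let $\xi\in\R$ and $\beta_\eps\to\beta\in[0,\infty)$. Set
\[
\alpha=s_+\sqrt{\frac{\beta}{8\nu}},\qquad m=\alpha\coth\alpha ,
\]
functions of $\alpha$ being extended to $\alpha=0$ by continuity. Let $\Gamma_t$, $0\le t\le T$, be a smooth family of links with normal velocity
\begin{equation}\label{eq:law}
\mathbf V=\bv^\perp+m\,\bk ,
\end{equation}
where $\bv^\perp$ is the normal part of $\bv$ and $\bk$ is the curvature vector. If $Q^\eps(0)$ has a disclination along $\Gamma_0$, then $Q^\eps(t)$ has a disclination along $\Gamma_t$ for every $t\in[0,T]$.

Moreover, $\bu^\eps\to\bv$ in $L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$, and
\begin{align}
\frac1\ell\int_0^T\|H^\eps\|_{L^2}^2\,dt&\to\frac{e_*}2\Big(m+\frac{\alpha^2}{\sinh^2\alpha}\Big)\int_0^T\!\!\int_{\Gamma_t}|\bk|^2\,d\cH^1dt,\label{eq:diss1}\\
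\frac\nu{\delta_\eps\ell}\int_0^T\|\nabla(\bu^\eps-\bv)\|_{L^2}^2\,dt&\to\frac{e_*}2\Big(m-\frac{\alpha^2}{\sinh^2\alpha}\Big)\int_0^T\!\!\int_{\Gamma_t}|\bk|^2\,d\cH^1dt.\label{eq:diss2}
\end{align}
\end{theorem}

So the limiting fluid does not feel the liquid crystal. Nevertheless, if $\beta>0$, replacing $\bu^\eps$ by its strong limit $\bv$ in \eqref{eq:Q} gives the wrong motion, namely \eqref{eq:law} with $m=1$ (Remark~\ref{rem:passive}). For a plane loop in a fluid at rest we obtain the whole evolution, including the extinction.

\begin{corollary}\label{cor}{\bf [Lifetime of a loop].}
In Theorem~\ref{thm:main}, let $\bv=0$ and let $\Gamma_0$ be a plane Jordan curve, contained in a ball and enclosing the area $\mathsf A$. Put
\[
T_*=\frac{\mathsf A}{2\pi}\,\frac{\tanh\alpha}{\alpha}.
\]
Then $\ell^{-1}E(Q^\eps(t))$ tends to $e_*|\Gamma_t|>0$ for $t<T_*$, and to $0$ for $t\ge T_*$.
\end{corollary}

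The mobility $m$ diverges with $\beta$. The next result shows that the range of Theorem~\ref{thm:main} is optimal.

\begin{theorem}\label{thm:super}{\bf [Lack of smooth motion for stronger coupling].}
Let $\xi\in\R$ and $\beta_\eps\to\infty$; for instance, let $\delta_\eps$ be independent of $\eps$. Suppose that $\Gamma_t$ is a smooth family of links and that $Q^\eps(t)$ has a disclination along $\Gamma_t$ for every $t\in[0,T]$, where $T>0$. Then $\bk\equiv0$.
\end{theorem}

We do not identify the motion on shorter time scales in this last regime, nor do we treat reconnections.

The proof of Theorem~\ref{thm:main} is a relative energy argument, in the spirit of \cite{JSm,FLS}. There is no Jacobian for $\mathbb Z_2$ defects, and weak solutions satisfy no local energy inequality. We replace both by lower bounds on slightly tilted sections of space-time, an idea related to the product estimate of Sandier and Serfaty \cite{SSp}. The backflow lives on all scales between $\eps$ and $1$ around the actual core, whose distance to $\Gamma_t$ is only $o(1)$. We build a corrector that follows this core, smoothed separately at each scale. Its role is similar to that of the oscillating test functions of Cioranescu--Murat \cite{CM} and Allaire \cite{All}.

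Section~\ref{sec:phys} explains the scaling and is not used in the proofs. Section~\ref{sec:basic} contains a priori estimates, Section~\ref{sec:core} the analysis of the core, and Section~\ref{sec:corr} the construction of the corrector. Theorem~\ref{thm:main} and Corollary~\ref{cor} are proved in Section~\ref{sec:law}, and Theorem~\ref{thm:super} in Section~\ref{sec:super}. The topological lemmas are proved in the Appendix.

\subsection*{Notational Conventions}
We drop the superscript $\eps$ and take $\eps$ small. The norm of $L^2(\TT)$ is $\|\cdot\|$, and for tensor fields
\[
\langle G,G'\rangle=\ell^{-1}\int_{\TT}G:G'\,dx,\qquad \|G\|_\ell^2=\langle G,G\rangle .
\]
We write $[\phi]_0^t=\phi(t)-\phi(0)$, and $|\Gamma|$ for the length of $\Gamma$. Constants $C$ are independent of $\eps$. The symbol $o(1)$ denotes a quantity that tends to zero with $\eps$. Both are uniform with respect to time, cross-sections and scales. They may depend on the tube radius $R$ introduced below, but the constants $C_0$ and $c_0$ do not depend on $R$.

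\section{Physical aspects}\label{sec:phys}

\subsection{Non-dimensionalisation and the Ericksen number}
Let $\hat\rho$, $\hat\eta$, $\hat L$ and $\hat\Gamma$ be the density, the shear viscosity, the elastic constant and the rotational diffusion constant. We measure lengths by the size $\hat l$ of the loop, and time by the relaxation time $\hat l^2/(\hat\Gamma\hat L)$. Then $\eps$ is the ratio of the core size to $\hat l$, and
\[
\nu=\frac{\hat\eta}{\hat\rho\hat\Gamma\hat L},\qquad \delta_\eps=\frac1{\hat\rho\hat\Gamma^2\hat L}.
\]
The Ericksen number $\hat\eta\hat l\hat u/\hat L$ built on the velocity $\hat u=\hat\Gamma\hat L/\hat l$ equals $\nu/\delta_\eps$. Theorem~\ref{thm:main} is therefore a high Ericksen number limit at fixed Reynolds number, and the critical Ericksen number is of order $|\log\eps|^2$. In terms of the rotational viscosity $\gamma_1=2s_+^2/\hat\Gamma$, the parameter $\alpha$ is the limit of $\frac14|\log\eps|\sqrt{\gamma_1/\hat\eta}$. For $\eps=10^{-3}$ and $\gamma_1=\hat\eta$, this number is about $1.7$.

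\subsection{The origin of the mobility}
The energy of a disclination is spread evenly over the distances $\eps^s$, $0<s<1$. Let $W(s)\bk$ be the backflow at distance $\eps^s$. There the director pattern slips through the fluid with velocity $F(s)\bk$, where $F=m-W$, and exerts on it the force $e_*\ell F(s)\bk\,ds$ per unit length. The total force is the tension $e_*\ell\bk$, so $\int_0^1F=1$. The logarithmic term of the planar Stokeslet gives
\[
W(0)=0,\qquad W'(s)=\frac{\beta e_*}{4\pi\nu}\int_s^1F=\alpha^2\int_s^1F .
\]
The solution is $m=\alpha\coth\alpha$ and $F(s)=\alpha\cosh(\alpha(1-s))/\sinh\alpha$. The corresponding powers $r^{\pm\alpha/\ell}$ of the distance are those found formally, for a point defect at small viscosity ratio, in \cite{KLM,TS}.

\section{A priori estimates}\label{sec:basic}

In Sections~\ref{sec:basic}--\ref{sec:corr} we assume only that $E(Q(0))\le C\ell$. The field $\bw=\bu-\bv$ has zero mean. Set
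\[
\fa(\bw,\bw')=\frac{\nu\ell}{\beta_\eps}\int_{\TT}\nabla\bw:\nabla\bw',\qquad \cK=\frac{\ell}{2\beta_\eps}\|\bw\|^2,\qquad \cD=\fa(\bw,\bw)+\|H\|_\ell^2,\qquad\Theta=1+\sqrt{\cD}.
\]
For a.e.\ $t$ and every Lipschitz vector field $\bB$, integration by parts gives
\begin{equation}\label{eq:stress}
\int_{\TT}H:(\bB\cdot\nabla Q)=\int_{\TT}\big(e(Q)\,\nabla\cdot\bB-\nabla Q\odot\nabla Q:\nabla\bB\big).
\end{equation}
For traceless $G$ we have $\Sigma:G=-H:S(G,Q)$ and
\begin{equation}\label{eq:Sbound}
|S(G,Q)|^2\le C|G|^2(1+f_B(Q)).
\end{equation}
In particular, for every smooth divergence-free $\bp$,
\begin{multline}\label{eq:weak}
\frac\ell{\beta_\eps}\bigg\{\Big[\int_{\TT}\bw\cdot\bp\Big]_0^t+\int_0^t\!\!\int_{\TT}\big((\bu\cdot\nabla\bw+\bw\cdot\nabla\bv)\cdot\bp-\bw\cdot\partial_t\bp\big)\bigg\}\\
+\int_0^t\Big(\fa(\bw,\bp)+\langle H,\bp\cdot\nabla Q-S(\nabla\bp,Q)\rangle\Big)=0 .
\end{multline}

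\begin{lemma}\label{lem:energy}
We have $\sup_{[0,T]}(\cK+E/\ell)+\int_0^T\cD\le C$ and, for every $t\le T$,
\begin{equation}\label{eq:rel}
[\cK+E/\ell]_0^t+\int_0^t\cD\le C\int_0^t\cK+\int_0^t\langle H,\bv\cdot\nabla Q\rangle+o(1).
\end{equation}
\end{lemma}
\begin{proof}
Test \eqref{eq:u} with $\bv$, and combine the result with \eqref{eq:energy} and the equation of $\bv$. The left-hand side of \eqref{eq:rel} is then at most
\[
\int_0^t\Big(-\frac\ell{\beta_\eps}\int_{\TT}(\bw\cdot\nabla\bv)\cdot\bw+\langle H,\bv\cdot\nabla Q\rangle-\langle H,S(\nabla\bv,Q)\rangle\Big).
\]
By \eqref{eq:stress} and \eqref{eq:Sbound}, the three terms are bounded by $C\cK$, $CE/\ell$ and $C(\cD(1+\eps^2E)/\ell)^{1/2}$. Gronwall's lemma gives the first claim, and \eqref{eq:rel} follows.
\end{proof}

\begin{lemma}\label{lem:trace}
For a.e.\ $t$ and every $\bp\in H^1(\TT)$ with zero mean, $\|\bp\cdot\nabla Q\|_\ell^2\le C\Theta\ell\,\|\nabla\bp\|^2$.
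\end{lemma}
\begin{proof}
Take any point as the origin. Use \eqref{eq:stress} with $x/\max\{|x|,r\}$ multiplied by a fixed cut-off. Without the cut-off, the integrand on the right equals $(3e-|\nabla Q|^2)/r$ in $B_r$. Outside $B_r$ it equals $(2e-|\nabla Q|^2+|\partial_{|x|}Q|^2)/|x|\ge0$. Hence
\[
\int_{B_r}|\nabla Q|^2\le Cr\big(E+\|H\|\,\|\nabla Q\|\big)\le Cr\ell\Theta .
\]
Summing over dyadic shells gives $\int_{|x|>\eps^6}|\nabla Q|^2/|x|\le C\ell^2\Theta$. Next, $\|\Delta Q\|\le\|H\|+C\eps^{-3}$, so by Hardy's inequality
\[
\int_{|x|<\eps^6}\frac{|\nabla Q|^2}{|x|}\le C\|\nabla Q\|_{L^2(B_{\eps^6})}\|\Delta Q\|\le C\sqrt\ell\,\|H\|+C\sqrt{\ell\Theta}\le C\ell\Theta .
\]
Therefore $(1-\Delta)^{-1}|\nabla Q|^2\le C\ell^2\Theta$ pointwise. By Schur's test, the operator $|\nabla Q|(1-\Delta)^{-1}|\nabla Q|$ has norm at most $C\ell^2\Theta$ on $L^2$. Equivalently, $\int|\bp|^2|\nabla Q|^2\le C\ell^2\Theta\|\bp\|_{H^1}^2$.
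\end{proof}

We do not assume that $Q$ is bounded, and use a truncation instead. Fix $K$ such that $\mathcal U\subset\{|Q|<K\}$ and $f_B$ is radially increasing for $|Q|\ge K$. Let $\varpi$ be smooth, with $0\le\varpi'\le1$, $\varpi(s)=s$ for $s\le K$, and $\varpi$ constant for $s\ge K+1$. Put
\[
\Pi(Q)=\varpi(|Q|)\,Q/|Q|,\qquad\tQ=\Pi(Q).
\]
The derivative $\Pi'(Q)$ is symmetric with eigenvalues in $[0,1]$. It follows that $e(\tQ)\le e(Q)$ and
\begin{equation}\label{eq:trunc}
|\nabla Q-\nabla\tQ|^2+|\nabla Q\odot\nabla Q-\nabla\tQ\odot\nabla\tQ|\le C\big(e(Q)-e(\tQ)\big).
\end{equation}
The part of $S$ that is quadratic in $Q$ is a multiple of $Q$. For $|Q|\ge K+1$ we have $\Pi'(Q)Q=0$ and $|\Pi'(Q)|\le C/|Q|$. Thus
\begin{equation}\label{eq:tQ}
\partial_t\tQ+\bu\cdot\nabla\tQ=\Pi'(Q)H+O(|\nabla\bu|).
\end{equation}
Since $\beta_\eps\le C\ell^2$, Lemmas~\ref{lem:energy} and~\ref{lem:trace} give the crude bound
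\begin{equation}\label{eq:crude}
\int_0^T\Theta^{-1}\|\partial_t\tQ\|_\ell^2\,dt\le C\ell^2 .
\end{equation}

\section{Structure and kinematics of the core}\label{sec:core}

\subsection{Cross-sections}
Fix a small $R>0$ and let $\DD=\{y\in\R^2:|y|<3R\}$. A circle of radius at least a fixed $\rho_0>0$ is \emph{tame} for a map $q$ if the one dimensional energy $\oint(\frac12|q'|^2+\eps^{-2}f_B(q))$ is at most $\eps^{-1/2}$. On a tame circle, $\dist(q,\cN)\le C\eps^{1/4}$. A tame circle is \emph{essential} if the loop $q$ is non-contractible in $\mathcal U$, and \emph{trivial} otherwise.

\begin{lemma}\label{lem:cyl}
Let $q$ be an $H^1$ map on a plane annulus or on a flat cylinder. If one boundary circle is essential and the other is trivial, then the energy of $q$ is at least $e_*\ell/8$.
\end{lemma}

For $q\in H^1(\DD)$, let $\mu(q)$ be the proportion of radii $\rho\in(R/2,R)$ for which $\{|y|=\rho\}$ is essential. Put
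\[
e'=\frac12|\nabla_yq|^2+\frac{f_B(q)}{\eps^2},\quad X=\frac1\ell\int_\DD e'-e_*,\quad A=\frac1\ell\int_\DD|y|^2e',\quad Y=|X|+A+1_{\{\mu<1/2\}}.
\]
Let $r_0=\ell^{-20}=\eps^{\sigma_0}$, so that $\sigma_0=o(1)$, and let $\varsigma(\lambda)=\min\{1,\ell^{-1}\log_+\lambda\}$. Given a centre $\bar y$ with $|\bar y|\le R$, let $\mathbf e_\vartheta$ be the angular unit vector about $\bar y$. Define
\[
s=\varsigma\Big(\frac1{|y-\bar y|}\Big),\qquad\omega=\frac k{|y-\bar y|}1_{\{\eps<|y-\bar y|<r_0\}},\qquad M=\omega\,\mathbf e_\vartheta\otimes\frac{\mathbf e_\vartheta\cdot\nabla_yq}{|\mathbf e_\vartheta\cdot\nabla_yq|},
\]
where $0/0$ is a fixed unit tensor. Thus $M$ is a model for $\nabla_yq$, and $|\mathbf b\cdot M|=\omega|\mathbf b\cdot\mathbf e_\vartheta|$ for any vector $\mathbf b$. The distance to the model is
\begin{equation}\label{eq:N}
N=\frac1\ell\int_\DD\Big(\frac12|\nabla_yq-M|^2+\frac{f_B(q)}{\eps^2}\Big)=\frac1\ell\int_\DD\Big(e'-\omega|\mathbf e_\vartheta\cdot\nabla_yq|+\frac{\omega^2}2\Big)\le X+2e_* .
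\end{equation}
For $g\in C^1[0,1]$ we have, with $C_0$ depending on $g$,
\begin{equation}\label{eq:weight}
\frac1\ell\int_\DD\big|g(\varsigma(|\nabla_yq|))-g(s)\big|\,|\nabla_yq|^2\le C_0(N+1/\ell).
\end{equation}
Indeed, the first factor is $O(1/\ell)$ where $0<\omega/2\le|\nabla_yq|\le2\omega$, and elsewhere $|\nabla_yq|\le2|\nabla_yq-M|$.

\begin{lemma}\label{lem:centre}
If $\mu(q)\ge1/4$, then $X\ge-o(1)$, and $N\le2|X|+o(1)$ for some $\bar y$. Moreover, let $g\in C^1[0,1]$ have zero mean, and put $\Psi(G)=\frac12g(\varsigma(|G|))|G|^2$. Then for Lipschitz $\phi$,
\begin{equation}\label{eq:Psi}
\Big|\frac1\ell\int_\DD\phi\,\Psi(\nabla_yq)\Big|\le C_0\|\phi\|_{L^\infty}|X|+o(1)\|\phi\|_{W^{1,\infty}} .
\end{equation}
\end{lemma}

Both lemmas are proved in the Appendix.

\subsection{The excess}
Let $\Gamma_t$ be any smooth family of links, parametrised by $\gamma:Z\times[0,T]\to\TT$, where $Z$ is a finite union of circles. Let $(\bn_1,\bn_2,\bt)$ be a smooth positive orthonormal frame, with $\bt=\partial_z\gamma/j$ and $j=|\partial_z\gamma|$. We identify normal vectors with vectors of $\R^2$. For small $R$ we use the coordinates
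\[
x=\Phi(y,z,t)=\gamma+y_1\bn_1+y_2\bn_2,\qquad y\in\DD,
\]
in a tube around $\Gamma_t$. The frame and $\bk$ are extended independently of $y$. We have
\begin{equation}\label{eq:coord}
dx=J\,dy\,dz,\qquad J=j-\zeta_0,\qquad\zeta_0=j\,\bk\cdot y,\qquad\nabla=\bn_i\partial_{y_i}+J^{-1}\bt\,\big(\partial_z+O(|y|)\cdot\nabla_y\big),
\end{equation}
with smooth coefficients. Put $q=\tQ\circ\Phi$. Then $X,A,Y,\mu$ are functions of $p=(z,t)$. We let $\bar y(p)$ be a measurable minimiser of $N$, and extend $M$ by zero outside the tube. Define
\[
\mathcal O=\frac1\ell\Big(E(Q)-\int_{Z\times\DD}e'J\Big),\quad\cE=\int_ZY\,dz+\mathcal O,\quad\cA=\int_ZA\,dz,\quad\mathfrak b=|\{z:\mu<1/2\}| .
\]
The quantity $\ell\mathcal O$ is the sum of three nonnegative terms: $E(Q)-E(\tQ)$, the energy of $\tQ$ outside the tube, and the integral of $\frac12|\bt\cdot\nabla\tQ|^2$ inside it. We call $\cE(t)$ the \emph{excess}. It is bounded by Lemma~\ref{lem:energy}.

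By Lemma~\ref{lem:centre} and \eqref{eq:N}, $N\le CY+o(1)$. Since $\ell^{-1}\int|y|^2\omega^2=2e_*|\bar y|^2+o(1)$, we also have $|\bar y|^2\le C(A+N)+o(1)$. Together with \eqref{eq:trunc} and \eqref{eq:coord}, this gives
\begin{equation}\label{eq:control}
\int_Z(N+|\bar y|^2)\,dz+\|\nabla Q-M\|_\ell^2+\|\nabla\tQ-M\|_\ell^2+\frac1\ell\int_{Z\times\DD}|\partial_zq|^2\le C\cE+o(1).
\end{equation}
Consequently, if $\cE(t)\to0$, then
\begin{equation}\label{eq:meas}
\ell^{-1}e(Q)\rightharpoonup e_*\cH^1\llcorner\Gamma_t,\qquad\ell^{-1}\nabla Q\odot\nabla Q\rightharpoonup e_*(\Id-\bt\otimes\bt)\,\cH^1\llcorner\Gamma_t .
\end{equation}
Our relative energy is
\[
\cF=\frac{E(Q)}\ell-e_*|\Gamma_t|+\frac1\ell\int_{Z\times\DD}\zeta_0e'=\int_ZjX\,dz+\mathcal O .
\]
We always have $X\ge-e_*$, and $X\ge-o(1)$ where $\mu\ge1/2$. Hence, for some $c_0>0$,
\begin{equation}\label{eq:coerc}
c_0\cE\le\cF+\cA+C\mathfrak b+o(1).
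\end{equation}
If $Q(t)$ has a disclination along $\Gamma_t$, then $\cA(t)$ and $\cF(t)$ tend to zero by (a). All circles but a set of measure $o(1)$ are tame, so $\mathfrak b(t)\to0$ by (b). In that case $\cE(t)\to0$.

\subsection{Tilted sections}
The lower bound for $X$ also holds on tilted sections. A section of small excess is thus almost minimal among its tilts, and the first variation of its energy must be small. In the next lemma, the variable $\tau$ will be either $z$ or a reparametrised time.

\begin{lemma}\label{lem:tilt}
Let $I=(\tau_0,\tau_1)$, let $q\in H^1_{loc}(\overline\DD\times\R)$, and let $\zeta(y,\tau)$ be Lipschitz, with $|\partial_\tau\zeta|\le\frac12$ and $|\zeta|+|\nabla_y\zeta|\le\eta\le1$. Assume that $q$ and $\zeta$ are either both $|I|$-periodic in $\tau$, or both independent of $\tau$ on each component of $\R\setminus I$. Put
\[
\mathsf R=C_0\int_IY\,d\tau+C_0\|\zeta\|_{L^\infty}\big(Y(\tau_0)+Y(\tau_1)\big)+\frac{C\eta^2}\ell\int_{I\times\DD}|\partial_\tau q|^2+o(1)(1+|I|),
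\]
the second term being absent in the periodic case. Then
\begin{equation}\label{eq:K1}
\frac1\ell\,\Big|\Big[\int_\DD\zeta e'\Big]_{\tau_0}^{\tau_1}+\int_{I\times\DD}\big((\nabla_y\zeta\cdot\nabla_yq):\partial_\tau q-e'\partial_\tau\zeta\big)\Big|\le\mathsf R .
\end{equation}
If moreover $|\nabla_y\partial_\tau\zeta|\le1$ and $g\in C^1[0,1]$ has zero mean, then
\begin{equation}\label{eq:K2}
\frac1\ell\,\Big|\int_{I\times\DD}g(\varsigma(|\nabla_yq|))\,(\nabla_y\zeta\cdot\nabla_yq):\partial_\tau q\Big|\le\mathsf R .
\end{equation}
\end{lemma}
\begin{proof}
The constants in $\mathsf R$ may change from line to line. In the non-periodic case we enlarge $I$ by $\|\zeta\|_{L^\infty}$ at both ends. This does not change the left-hand sides, and it accounts for the second term of $\mathsf R$.

For $\lambda\in[-1,1]$, the change of variables $\tau'=\tau-\lambda\zeta(y,\tau)$ is bi-Lipschitz. The map $q^\lambda(y,\tau')=q(y,\tau)$ satisfies
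\begin{equation}\label{eq:chain}
\nabla_yq^\lambda=\nabla_yq+\frac{\lambda\nabla_y\zeta\otimes\partial_\tau q}{1-\lambda\partial_\tau\zeta},\qquad\partial_\lambda q^\lambda=\frac{\zeta\,\partial_\tau q}{1-\lambda\partial_\tau\zeta},\qquad d\tau'=(1-\lambda\partial_\tau\zeta)\,d\tau .
\end{equation}

\emph{Step 1: the set of $\tau'\in I$ with $\mu(q^{\pm1}(\cdot,\tau'))<1/4$ has measure at most $\mathsf R$.}
We treat the sign $+$. The set where $\mu(q^0)<1/2$ has measure at most $\int_IY$. If $\mu(q^0)\ge1/2$ and $\mu(q^1)<1/4$, there is a set of radii $\rho$, of measure at least $R/8$, that are essential for $q^0$ but not for $q^1$. For almost every such $(\rho,\tau')$,
\[
R^3\oint_{|y|=\rho}e'(q^1)+\int_0^1\!\oint_{|y|=\rho}\big(R^3e'(q^\lambda)+R^{-3}|\partial_\lambda q^\lambda|^2\big)\,d\lambda\ge\frac{e_*\ell}8 .
\]
If the circle is not tame for $q^1$, this follows from the first term. Otherwise it follows from Lemma~\ref{lem:cyl}, on a cylinder of height $R^3$. Integrate in $\rho$ and $\tau'$, use \eqref{eq:chain}, and divide by $R\ell$. Since $R^2\le4|y|^2$ on the region of integration, the terms containing $e'(q)$ are bounded by $C_0\int A$. This proves the claim.

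\emph{Step 2.} Let $\mathsf I$ be the left-hand side of \eqref{eq:K1} without the absolute value. By \eqref{eq:chain},
\[
\int_IX(q^{\pm1})\,d\tau'=\int_IX(q)\,d\tau\pm\mathsf I+O\Big(\frac{\eta^2}\ell\int_{I\times\DD}|\partial_\tau q|^2\Big).
\]
The boundary terms in $\mathsf I$ come from the displacement of the ends of $I$ by $\pm\zeta$. In the periodic case they cancel. By Step 1 and Lemma~\ref{lem:centre}, the negative part of $X(q^{\pm1})$ has integral at most $\mathsf R$. Using both signs, we obtain $|\mathsf I|\le\mathsf R$, and then also $\int_I|X(q^{\pm1})|\le\mathsf R$.

\emph{Step 3.} We use \eqref{eq:Psi} where $\mu\ge1/4$, and the trivial bound $C_0\|\phi\|_{L^\infty}(|X|+e_*)$ elsewhere. By Steps 1 and 2, each of the quantities
\[
\int_{I\times\DD}\Psi(\nabla_yq^1),\qquad\int_{I\times\DD}(1-\partial_\tau\zeta)\Psi(\nabla_yq),\qquad\Big[\int_\DD\zeta\,\Psi(\nabla_yq)\Big]_{\tau_0}^{\tau_1}
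\]
is at most $\ell\mathsf R$ in absolute value. Distinguishing the cases $|G'|\le|G|/2$ and $|G'|>|G|/2$, we find
\[
\big|\Psi(G+G')-\Psi(G)-g(\varsigma(|G|))\,G:G'\big|\le C_0\big(|G'|^2+|G|^2/\ell\big).
\]
By \eqref{eq:chain}, the first quantity is therefore the sum of the other two and of the integral in \eqref{eq:K2}, up to an error $\ell\mathsf R$. This proves \eqref{eq:K2}.
\end{proof}

Fix $T'\in(0,T]$. To apply the lemma in time, we freeze $q$ and $\zeta$ outside $[0,T']$ and use the variable $\tau=\int_0^t\Theta$. Then $|I|\le C$, and $\partial_\tau q\in L^2$ by \eqref{eq:crude}. The left-hand sides of \eqref{eq:K1} and \eqref{eq:K2} are invariant under this change of variable. As $\Theta\ge1$, it suffices to check the conditions on $\zeta$ in the variable $t$. After integration over $Z$, the bound $\mathsf R$ becomes
\begin{equation}\label{eq:Rtime}
C_0\cY+C_0\|\zeta\|_{L^\infty}\big(\cE(0)+\cE(T')\big)+C\eta^2\cV+o(1),
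\end{equation}
where
\[
\cY=\int_0^{T'}\Theta\,\cE\,dt,\qquad\cV=\int_0^{T'}\frac1{\Theta\ell}\int_{Z\times\DD}|\partial_tq|^2\,dt\le C\ell^2 .
\]

A first consequence is that the core is nearly straight and nearly at rest at each small scale. We set $\bar y=0$ for $t\notin[0,T']$.

\begin{lemma}\label{lem:transl}
Let $r=\eps^\sigma$ with $\sigma_0<\sigma<1$, and let $h=(h_1,h_2)$ with $|h_1|\le r$ and $|h_2|\le r^{3/2}$. Then
\[
(1-\sigma)^2\int_{Z\times(0,T')}\min\Big\{1,\frac{|\bar y(p+h)-\bar y(p)|}r\Big\}^2dp\le C\cY+o(1).
\]
\end{lemma}
\begin{proof}
Times within $r_0$ of $0$ or $T'$ contribute $o(1)$. By the triangle inequality and symmetry, we may assume that one component of $h$ vanishes and the other is positive. Let $\partial$ be the derivative in the direction of $h$. Put
\[
\theta(p)=(1-\sigma)\min\Big\{1,\frac{|\bar y(p+h)-\bar y(p)|}r\Big\},\qquad\psi(y,p)=\theta(p)\Big(1-\frac{|y-\bar y(p)|}r\Big)_+
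\]
if $p$ and $p+h$ both lie in $Z\times(0,T')$, and $\theta=\psi=0$ otherwise.

On each section, $\ell^{-1}\int|e'-\omega^2/2|\le C(N+\sqrt N)$. Also, for any $y_0$,
\[
\frac1{2\ell}\int\Big(1-\frac{|y-y_0|}r\Big)_+\omega^2\,dy=e_*(1-\sigma)\Big(1-\frac{|\bar y-y_0|}r\Big)_++O(1/\ell),
\]
as one sees by splitting the integral at $|y-\bar y|=r$. Hence
\begin{equation}\label{eq:tent}
\frac1\ell\int_\DD\psi(y,p)\big(e'(y,p)-e'(y,p+h)\big)dy\ge\frac{e_*}2\theta(p)^2-C\big(N(p)+N(p+h)+1/\ell\big).
\end{equation}
Let $\zeta(y,p)=|h|\int_0^1\psi(y,p-\lambda h)\,d\lambda$, so that $\partial\zeta=\psi(\cdot,p)-\psi(\cdot,p-h)$. The integral in $p$ of the left-hand side of \eqref{eq:tent} is $\ell^{-1}\int e'\partial\zeta$. We estimate it by applying \eqref{eq:K1} to $\zeta/2$.

If $h$ is a time shift, then $\zeta$ vanishes at $t=0$ and $t=T'$, and we can take $\eta=r^{1/2}\le\ell^{-10}$. Since $\cV\le C\ell^2$, we obtain the bound $C\cY+C\eta\sqrt{\cV}+o(1)=C\cY+o(1)$.

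If $h$ is a shift in $z$, we use the periodic case for each $t$, with $\eta=1$. Here $|\nabla_y\zeta|\le\int_0^1\theta(p-\lambda h)\,d\lambda\le1$, and $\ell^{-1}\int_\DD|\nabla_yq|^2\le2(e_*+|X|)$. By \eqref{eq:control}, we obtain the bound
\[
C\Big(\int\theta^2dp+\cY\Big)^{1/2}(\cY+o(1))^{1/2}+C\cY+o(1).
\]
In both cases \eqref{eq:tent}, \eqref{eq:control} and Young's inequality give $\int\theta^2dp\le C\cY+o(1)$.
\end{proof}

\section{The backflow corrector}\label{sec:corr}

We keep the setting of Section~\ref{sec:core}. Constants may now depend on the profile $W$, but not on $T'$.

\begin{proposition}\label{prop:corr}
Let $W\in C^2[0,1]$ satisfy $W(0)=W'(1)=0$. There are a smooth divergence-free field $\bw_*$ on $\TT\times[0,T']$, of zero mean, and a function $\cR(t)$ with
\[
\cE\le\cR\le C,\qquad\int_0^{T'}\cR\,dt\le C\cY+o(1),
\]
such that $\cR$ bounds the left-hand side of \eqref{eq:control} and the following hold.
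\begin{itemize}
\item[(i)] $\|\bw_*\|_{L^\infty}+\sqrt\ell\,\|\nabla\bw_*\|\le C$.
\item[(ii)] $\|\bw_*\cdot\nabla Q-W(s)\,\bk\cdot M\|_\ell^2\le C\cR$.
\item[(iii)] For every divergence-free $\bp\in H^1(\TT)$ with zero mean,
\[
\Big|\,\ell\int_{\TT}\nabla\bw_*:\nabla\bp+\frac4{k^2}\big\langle W''(s)\,\bk\cdot M,\ \bp\cdot\nabla\tQ\big\rangle\Big|\le C\sqrt{\cR\ell}\,\|\nabla\bp\| .
\]
\item[(iv)] If $\liminf\beta_\eps>0$, then $\int_0^{T'}\big(\fa(\bw,\bw_*)+\langle H,\bw_*\cdot\nabla Q\rangle\big)dt=o(1)$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: superpositions of scales.} Write $r=\eps^\sigma$. Let $\phi$ be smooth with compact support in the unit disc. Let $\varrho\in C_c^\infty((-1,1)^2)$ and $\varrho_r(h)=r^{-5/2}\varrho(h_1/r,h_2/r^{3/2})$. Define functions of $(y,p)$ by
\begin{align*}
\cT_n[\phi]&=\int_{\sigma_0}^1W'(\sigma)\,r^n\phi\Big(\frac{y-\bar y(p)}r\Big)d\sigma,\\
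\cT_n[\phi;\varrho]&=\int_{\sigma_0}^1W'(\sigma)\,r^n\int\varrho_r(h)\,\phi\Big(\frac{y-\bar y(p-h)}r\Big)dh\,d\sigma .
\end{align*}
The second function is smooth and supported in $\{|y|\le R+r_0\}$. Its derivatives in $y_i$, $z$ and $t$ are, respectively,
\[
\cT_{n-1}[\partial_i\phi;\varrho],\qquad\cT_{n-1}[\phi;\partial_1\varrho],\qquad\cT_{n-3/2}[\phi;\partial_2\varrho].
\]
For $1\le\lambda\le\infty$ we have
\begin{equation}\label{eq:Ta}
\|\cT_n[\phi;\varrho]\|_{L^\lambda(\DD)}\le C\int_{\sigma_0}^1r^{n+2/\lambda}d\sigma .
\end{equation}

Let $\theta_\sigma(p)$ be the mean of $\min\{1,|\bar y(p-h)-\bar y(p)|/r\}$ over $|h_1|\le r$, $|h_2|\le r^{3/2}$. Put $\Lambda(p)^2=\int_{\sigma_0}^1(1-\sigma)^2\theta_\sigma^2\,d\sigma\le1$. We take
\[
\cR=C\Big(\cE+\int_Z\Lambda^2dz\Big)+o(1),
\]
with a positive $o(1)$ large enough to absorb those occurring below. Lemma~\ref{lem:transl} gives the bound on $\int\cR$. We claim that, for each $p$ and with $\bar\varrho=\int\varrho$,
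\begin{gather}
\sqrt\ell\,\|\cT_{-1}[\phi]\|_{L^2(\DD)}\le C,\label{eq:Tb}\\
\sqrt\ell\,\|\cT_{-1}[\phi;\varrho]-\bar\varrho\,\cT_{-1}[\phi]\|_{L^2(\DD)}+\|\cT_0[\phi;\varrho]-\bar\varrho\,\cT_0[\phi]\|_{L^\infty(\DD)}\le C\Lambda .\label{eq:Tc}
\end{gather}
Indeed, write the first difference as $\int W'(\sigma)\phi_\sigma\,d\sigma$. Then $\|\phi_\sigma\|_{L^\infty}\le C\theta_\sigma/r$ and $\|\phi_\sigma\|_{L^1}\le C\theta_\sigma r$, so
\[
\Big|\int_\DD\phi_\sigma\phi_{\sigma'}\Big|\le C\theta_\sigma\theta_{\sigma'}\exp(-\ell|\sigma-\sigma'|).
\]
Since $|W'(\sigma)|\le C(1-\sigma)$, Young's convolution inequality gives the $L^2$ bound in \eqref{eq:Tc}. The same argument with $\theta_\sigma$ replaced by $1$ gives \eqref{eq:Tb}. The second difference is bounded by $C\int|W'|\theta_\sigma\,d\sigma\le C\Lambda$.

The unsmoothed functions are explicit. If $\phi$ is constant on $\{|y|\le1/2\}$, then
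\begin{equation}\label{eq:Td}
\cT_0[\phi]=\phi(0)W(s)+o(1)\quad\text{uniformly.}
\end{equation}
If $\phi=\phi_0(|y|)\,y/|y|$ vanishes on $\{|y|\le1/2\}$, the substitution $\lambda=|y-\bar y|/r$ gives
\begin{equation}\label{eq:Te}
\Big\|\cT_{-1}[\phi]+\Big(\int_0^1\phi_0\Big)\Xi\Big\|_{L^2(\DD)}\le\frac C\ell,\qquad\Xi:=-\frac{W'(s)}\ell\,\frac{y-\bar y}{|y-\bar y|^2}\,1_{\{\eps<|y-\bar y|<r_0\}} .
\end{equation}
More precisely, the error is $O(\ell^{-2}|y-\bar y|^{-1})$ for $\eps<|y-\bar y|<r_0/2$. It is $O(\ell^{-1}|y-\bar y|^{-1})$ on the two adjacent dyadic annuli, and zero elsewhere.

\emph{Step 2: definition of $\bw_*$.} Fix $\varrho$ with $\int\varrho=1$, and a radial cut-off $\chi$ in the unit disc with $\chi=1$ on $\{|y|\le1/2\}$. Set
\[
\psi=\kappa_1\cT_1[y_2\chi;\varrho]-\kappa_2\cT_1[y_1\chi;\varrho],\qquad\bw_*=\nabla\times(\psi\bt)=\partial_{y_2}\psi\,\bn_1-\partial_{y_1}\psi\,\bn_2+\psi\,\nabla\times\bt ,
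\]
where $\kappa_i=\bk\cdot\bn_i$. Estimates \eqref{eq:Ta}--\eqref{eq:Tc} give (i), and also
\begin{equation}\label{eq:small}
\|\nabla\bw_*\|_{L^\infty}\le\frac C{\eps\ell},\qquad\|\bw_*\|_{L^3}+\|\partial_t\bw_*\|_{H^{-1}}\le Cr_0^{1/2}=C\ell^{-10}.
\end{equation}
By \eqref{eq:Tc} and \eqref{eq:Td}, $|\bw_*-W(s)\bk|\le C\Lambda+o(1)$ in the tube. Together with \eqref{eq:control}, this proves (ii).

For (iv), take $\bp=\bw_*$ in \eqref{eq:weak}. The norms of $\bu$ and $\bw$ in $L^\infty L^2\cap L^2H^1$ are $O(\sqrt\ell)$. By \eqref{eq:small}, the first line of \eqref{eq:weak} is therefore $O(\ell^{-8})$. By \eqref{eq:Sbound},
\[
\|S(\nabla\bw_*,Q)\|^2\le C\|\nabla\bw_*\|^2+C\eps^2E\,\|\nabla\bw_*\|_{L^\infty}^2\le C/\ell .
\]
Hence the term containing $S$ is $o(1)$, and (iv) follows.

\emph{Step 3: elimination of the pressure.} Let $\mathbf U=\cT_0[\chi;\varrho]\,\bk$. We write $\simeq$ for equality up to an error of norm $O(\sqrt{\cR/\ell})$ in $L^2(\TT)$. Expand $\nabla\mathbf U$ and $\nabla^2(\psi\bt)$ by \eqref{eq:coord}. There are three kinds of terms.
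\begin{itemize}
\item Terms of type $\cT_0$ or $\cT_1$ are $\simeq0$, by \eqref{eq:Ta}.
\item Terms of type $\cT_{-1}$ in which a derivative falls on $\varrho$ are $\simeq0$, by \eqref{eq:Tc} with $\bar\varrho=0$.
\item In the other terms, \eqref{eq:Tc} lets us remove the smoothing. Those carrying a factor $O(|y|)$ are then $\simeq0$ by \eqref{eq:Tb} and \eqref{eq:control}, since $|y|\le|\bar y|+r_0$ on their support.
\end{itemize}
Now $\nabla\chi=\chi'\,y/|y|$ and $\Delta(y\chi)=(3\chi'+|y|\chi'')\,y/|y|$. The two radial profiles have integrals $-1$ and $-2$. So \eqref{eq:Te} yields
\[
\nabla\mathbf U\simeq\bk\otimes\Xi,\qquad\nabla\times\bw_*\simeq-(\Delta_y\psi)\,\bt\simeq2\,\Xi\times\bk\simeq2\,\nabla\times\mathbf U .
\]
As $\bp$ is divergence-free, $\int\nabla\bB:\nabla\bp=\int(\nabla\times\bB)\cdot(\nabla\times\bp)$ for every $\bB\in H^1$. We use this for $\bB=\bw_*$ and $\bB=\mathbf U$, and replace $J$ by $j$ at the cost of a factor $O(|y|)$. This gives
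\begin{equation}\label{eq:lap}
\ell\int_{\TT}\nabla\bw_*:\nabla\bp=2\ell\int_Zj\int_\DD\Xi\cdot\nabla_y(\bk\cdot\bp)\,dy\,dz+O\big(\sqrt{\cR\ell}\,\|\nabla\bp\|\big).
\end{equation}

\emph{Step 4: proof of (iii).} On a fixed section, let $\bar\varphi(\sigma)$ be the mean of $\bk\cdot\bp$ on the circle $|y-\bar y|=\eps^\sigma$. Recall that the mean of $|\bp|^2$ on a circle of radius $r\le r_0$ is at most $C|\log r|\,\|\bp\|_{H^1(\DD)}^2$. Since $W'(1)=0$,
\[
2\ell\int_\DD\Xi\cdot\nabla_y(\bk\cdot\bp)=4\pi\int_{\sigma_0}^1W'\bar\varphi'\,d\sigma=-4\pi\int_{\sigma_0}^1W''\bar\varphi\,d\sigma+O\big(\sqrt{\log\ell}\,\|\bp\|_{H^1(\DD)}\big).
\]
The same bound on circles gives $\ell^{-1}\int\omega^2|\bp|^2dx\le C\ell\|\nabla\bp\|^2$. Thus, in the second term of (iii), we may replace $\nabla\tQ$ by $M$ and $J$ by $j$, with an error $O(\sqrt{\cR\ell}\,\|\nabla\bp\|)$. Finally, by Poincar\'e's inequality on circles,
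\[
\frac1\ell\int_\DD W''(s)\,\omega^2(\bk\cdot\mathbf e_\vartheta)(\bp\cdot\mathbf e_\vartheta)\,dy=\pi k^2\int_{\sigma_0}^1W''\bar\varphi\,d\sigma+O\big(\ell^{-1/2}\|\nabla_y\bp\|_{L^2(\DD)}\big).
\]
Multiply the last two displays by $j$, integrate over $Z$, and compare with \eqref{eq:lap}. This proves (iii).
\end{proof}

\section{The motion law}\label{sec:law}

We now make the assumptions of Theorem~\ref{thm:main}, and parametrise $\Gamma_t$ so that $\partial_t\gamma=\bv(\gamma,t)+m\bk$. At time $0$, the quantities $\cK$, $\cF$, $\cA$, $\mathfrak b$ and $\cE$ are all $o(1)$. Define
\[
F(s)=\frac{\alpha\cosh(\alpha(1-s))}{\sinh\alpha},\qquad W=m-F .
\]
Then
\begin{equation}\label{eq:profile}
W(0)=W'(1)=0,\qquad\int_0^1F=1,\qquad-\frac{4\nu}{k^2}W''=\beta F .
\end{equation}
Let $\bw_*$ be the corrector on $[0,T']$ with this profile. If $\beta=0$, then $W=0$ and $\bw_*=0$.

Let $\bB$ be a smooth vector field on $\TT\times[0,T]$ with $\bB\circ\Phi=\partial_t\Phi$. In the tube, $\bB=\bv+m\bk+O(|y|)$. Put
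\[
H_*=(\bv+\bw_*-\bB)\cdot\nabla Q,\qquad\widehat H=H-H_*,\qquad\widehat\bw=\bw-\bw_*,\qquad\hD=\fa(\widehat\bw,\widehat\bw)+\|\widehat H\|_\ell^2 .
\]
Proposition~\ref{prop:corr}(i) and (ii) give
\begin{equation}\label{eq:Hstar}
\|H_*\|_\ell\le C,\qquad\|H_*+F(s)\,\bk\cdot M\|_\ell^2\le C\cR,\qquad\Theta\le C+\hD^{1/2} .
\end{equation}
Let $\dot Q=\partial_t\tQ+\bB\cdot\nabla\tQ$, which equals $\partial_tq$ in the tube. By \eqref{eq:tQ} and Lemma~\ref{lem:trace},
\begin{equation}\label{eq:Qdot}
\dot Q=\Pi'(Q)\widehat H-\widehat\bw\cdot\nabla\tQ+O(|\nabla\bu|),\qquad\|\widehat\bw\cdot\nabla\tQ\|_\ell^2\le C\beta_\eps\Theta\hD .
\end{equation}
Since $\beta_\eps$ and $\int_0^T\|\nabla\bu\|^2$ are bounded, it follows that
\begin{equation}\label{eq:V}
\cV\le C\int_0^{T'}\Theta^{-1}\|\dot Q\|_\ell^2\le C\int_0^{T'}\hD+o(1).
\end{equation}

\subsection{The relative energy inequality}

\begin{proposition}\label{prop:gronwall}
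Let $R$ be small enough. If $\mathfrak b(t)\le\eps^{1/4}$ for all $t\le T'$, then
\[
\cK(T')+\cE(T')+\int_0^{T'}\hD\,dt=o(1),
\]
uniformly in $T'\le T$.
\end{proposition}
\begin{proof}
Time integrals and brackets refer to $[0,T']$, and $\iint$ denotes integration over $Z\times\DD$ with respect to $dy\,dz$. Call a quantity \emph{negligible} if, for every small $\eta>0$, its absolute value is at most
\[
\eta\int\hD+C_\eta\cY+C_0R\,\cE(T')+o(1),
\]
where $C_0$ is independent of $\eta$ and $R$. We write $\approx$ for equality up to a negligible quantity.

There are two sources of negligible terms. First, since $\cR\le C$, \eqref{eq:Hstar} gives $\Theta\cR\le\eta\hD+C_\eta\cR$. Together with \eqref{eq:V}, this shows that
\begin{equation}\label{eq:negl}
\int(\cR\,\Theta\hD)^{1/2}\approx0,\qquad\int\cR^{1/2}\|\dot Q\|_\ell\approx0 .
\end{equation}
Second, let $\zeta$ be $\zeta_0$ or $|y|^2$, so that $|\zeta|\le C_0R$. Apply Lemma~\ref{lem:tilt} in time to $\eta\zeta$, and divide by $\eta$. By \eqref{eq:Rtime} and \eqref{eq:V}, the left-hand sides of \eqref{eq:K1} and \eqref{eq:K2} for $\zeta$, integrated over $Z$, are negligible.

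\emph{Step 1: the dissipation.} We have the identity
\[
\cD-\hD=\big\{\fa(\bw,\bw_*)+\langle H,H_*\rangle\big\}+\big\{\fa(\widehat\bw,\bw_*)+\langle\widehat H,H_*\rangle\big\}.
\]
By Proposition~\ref{prop:corr}(iv), the integral of the first brace is $\int\langle H,(\bv-\bB)\cdot\nabla Q\rangle+o(1)$. For $\beta=0$ this is trivial.

We turn to the second brace. By \eqref{eq:trunc}, $\|H_*-\Pi'(Q)H_*\|_\ell^2\le C\cE$. Using the symmetry of $\Pi'(Q)$, and then \eqref{eq:Qdot}, \eqref{eq:Hstar} and \eqref{eq:negl}, we obtain
\[
\int\langle\widehat H,H_*\rangle\approx\int\langle\Pi'(Q)\widehat H,H_*\rangle\approx-\int\big\langle\dot Q+\widehat\bw\cdot\nabla\tQ,\ F(s)\,\bk\cdot M\big\rangle .
\]
On the other hand,
\[
\int\fa(\widehat\bw,\bw_*)\approx\int\big\langle\widehat\bw\cdot\nabla\tQ,\ F(s)\,\bk\cdot M\big\rangle .
\]
For $\beta>0$, this follows from Proposition~\ref{prop:corr}(iii), \eqref{eq:profile} and $\beta_\eps\to\beta$. For $\beta=0$, the left-hand side vanishes and the right-hand side is $o(1)$ by \eqref{eq:Qdot}. Therefore
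\begin{equation}\label{eq:step1}
\int\cD\approx\int\hD+\int\langle H,(\bv-\bB)\cdot\nabla Q\rangle-\int\langle\dot Q,F(s)\,\bk\cdot M\rangle .
\end{equation}

\emph{Step 2: the displacement of the core.} Since $\nabla_y\zeta_0=j\bk$, estimates \eqref{eq:weight} and \eqref{eq:control} give
\[
\frac1\ell\iint\big|JF(s)\,\bk\cdot M-F(\varsigma(|\nabla_yq|))\,\nabla_y\zeta_0\cdot\nabla_yq\big|^2\le C\cR .
\]
The function $F-1$ has zero mean. Using in turn \eqref{eq:negl}, \eqref{eq:K2} with $g=F-1$, and \eqref{eq:K1}, we get
\begin{equation}\label{eq:step2}
\int\langle\dot Q,F(s)\,\bk\cdot M\rangle\approx\frac1\ell\int\!\!\iint(\nabla_y\zeta_0\cdot\nabla_yq):\partial_tq\approx-\Big[\frac1\ell\iint\zeta_0e'\Big]+\frac1\ell\int\!\!\iint e'\,\partial_t\zeta_0 .
\end{equation}
Likewise, \eqref{eq:K1} with $\zeta=|y|^2$ gives
\begin{equation}\label{eq:moment}
[\cA]\approx-\frac2\ell\int\!\!\iint(y\cdot\nabla_yq):\partial_tq\approx0,
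\end{equation}
because the last integral is bounded by $C\int\cA^{1/2}\|\dot Q\|_\ell$.

\emph{Step 3: the variation of length.} In the tube, $\nabla\cdot\bB=\partial_tJ/J$. The matrix $\bn_i\cdot(\bn_l\cdot\nabla)\bB=\bn_i\cdot\partial_t\bn_l$ is skew-symmetric. At $y=0$ we also have
\[
\bt\cdot(\bn_i\cdot\nabla)\bB+\bn_i\cdot(\bt\cdot\nabla)\bB=\partial_t(\bt\cdot\bn_i)=0 .
\]
Hence $|\nabla\tQ\odot\nabla\tQ:\nabla\bB|\le C(|\bt\cdot\nabla\tQ|^2+|y|^2e')$ in the tube. By \eqref{eq:stress} and \eqref{eq:trunc}, $\langle H,\bB\cdot\nabla Q\rangle=\ell^{-1}\iint e'\,\partial_tJ+O(\cE)$. As $J+\zeta_0=j$, we conclude that
\begin{equation}\label{eq:step3}
\langle H,\bB\cdot\nabla Q\rangle+\frac1\ell\iint e'\,\partial_t\zeta_0=\int_Z(e_*+X)\,\partial_tj\,dz+O(\cE)=e_*\frac d{dt}|\Gamma_t|+O(\cE).
\end{equation}

\emph{Step 4.} Insert \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3} into \eqref{eq:rel}, and add \eqref{eq:moment}. Up to a negligible quantity,
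\[
[\cK+\cF+\cA]+\int\hD\le C\int\cK .
\]
We now use \eqref{eq:coerc} and the hypothesis on $\mathfrak b$. Choose first $R$ with $C_0R\le c_0/2$, and then $\eta\le1/2$. This gives
\[
\cK(T')+\frac{c_0}2\cE(T')+\frac12\int_0^{T'}\hD\le C\int_0^{T'}\Theta\,(\cK+\cE)\,dt+o(1).
\]
The same inequality holds at every earlier time, with its own corrector. Since $\int_0^T\Theta\le C$, Gronwall's lemma completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We first remove the hypothesis on $\mathfrak b$. Suppose that $\cE(t)=o(1)$ at some time $t$. Then Lemma~\ref{lem:shell} of the Appendix applies with $\rho_0=R/2$, and gives
\[
|\{z:\mu(z,t)<3/4\}|\le C\ell\eps^{1/2}.
\]
At any time, the circles $(\rho,z)\in(R/2,R)\times Z$ that are not tame have measure at most $C\ell\eps^{1/2}$. For fixed $\eps$, two tame loops that are close enough in $L^2$ are uniformly close, hence homotopic. Moreover, $t\mapsto q(t)$ is uniformly continuous in $L^2$. So there is $h_\eps>0$, independent of $t$, with the following property. If $|t'-t|\le h_\eps$, the circles that are essential at time $t$ but not at time $t'$ have measure at most $C\ell\eps^{1/2}$. It follows that
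\[
\mathfrak b(t')\le C\ell\eps^{1/2}\le\eps^{1/4}\qquad\text{for }|t'-t|\le h_\eps .
\]
Starting from $t=0$, we alternate this argument with Proposition~\ref{prop:gronwall}. The errors do not accumulate, since the $o(1)$ in that proposition is independent of $T'$. After finitely many steps we reach $T$. Thus, with the corrector for $T'=T$,
\begin{equation}\label{eq:final}
\sup_{[0,T]}(\cK+\cE)+\int_0^T(\hD+\cR)\,dt\to0 .
\end{equation}

Property (a) of Definition~\ref{def:disc} now follows from \eqref{eq:meas}. Property (b) follows from Lemma~\ref{lem:shell}, with $\rho_0$ arbitrarily small, since $Q=\tQ$ on essential circles. The convergence of $\bu$ follows from Lemma~\ref{lem:energy}, because $\beta_\eps/\ell\to0$.

Let $\mathsf K=\int_0^T\int_{\Gamma_t}|\bk|^2$. By \eqref{eq:final} and \eqref{eq:Hstar},
\[
\lim\int_0^T\|H\|_\ell^2=\lim\int_0^T\|F(s)\,\bk\cdot M\|_\ell^2=e_*\mathsf K\int_0^1F^2 .
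\]
By \eqref{eq:final} and Proposition~\ref{prop:corr}(ii) and (iii) with $\bp=\bw_*$,
\[
\lim\int_0^T\fa(\bw,\bw)=\lim\int_0^T\fa(\bw_*,\bw_*)=e_*\mathsf K\int_0^1FW .
\]
Finally, $\int_0^1F^2=\frac12(m+\alpha^2/\sinh^2\alpha)$ and $\int_0^1FW=m-\int_0^1F^2$. This proves \eqref{eq:diss1} and \eqref{eq:diss2}.\hfill$\Box$

\begin{remark}\label{rem:passive}
The proof also applies, with $\bw=\bw_*=0$ and $\cK=0$, to equation \eqref{eq:Q} alone with a prescribed smooth divergence-free velocity $\bv$. It then gives \eqref{eq:law} with $m=1$. For $\bv=0$, this is motion by curvature for the disclinations of the Landau--de Gennes gradient flow.
\end{remark}

\subsection{Proof of Corollary~\ref{cor}}
By the theorems of Gage--Hamilton \cite{GH} and Grayson \cite{Gr}, the solution of $\mathbf V=m\bk$ is smooth and embedded for $t<T_*=\mathsf A/(2\pi m)$, and its length tends to zero as $t\to T_*$. Theorem~\ref{thm:main} gives the claim for $t<T_*$. For $t\ge T_*$ and any $T<T_*$, estimates \eqref{eq:energy}, \eqref{eq:diss1} and \eqref{eq:diss2} give
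\[
\limsup_{\eps\to0}\frac{E(Q(t))}\ell\le e_*|\Gamma_0|-e_*m\int_0^T\!\!\int_{\Gamma_{t'}}|\bk|^2\,d\cH^1dt'=e_*|\Gamma_T| .
\]
Now let $T\to T_*$.\hfill$\Box$

\section{Lack of smooth motion for stronger coupling}\label{sec:super}

We prove Theorem~\ref{thm:super}, using Sections~\ref{sec:core} and~\ref{sec:corr} with the given family $\Gamma_t$ and with $T'=T$. By assumption, $\cE(t)\to0$ for every $t$. Since $\cE$ is bounded and $\Theta$ is bounded in $L^2(0,T)$, we have $\cY\to0$.

Let $\bB$ be a smooth extension of $\bk$ to $\TT\times[0,T]$. By \eqref{eq:stress} and \eqref{eq:meas},
\[
\int_0^T\langle H,\bB\cdot\nabla Q\rangle\to e_*\int_0^T\!\!\int_{\Gamma_t}\bt\cdot(\bt\cdot\nabla)\bk=-e_*\int_0^T\!\!\int_{\Gamma_t}|\bk|^2 .
\]
Let $W$ be any profile as in Proposition~\ref{prop:corr}. By part (i), $|\fa(\bw,\bw_*)|\le C\sqrt{\cD/\beta_\eps}$. As $\beta_\eps\to\infty$, part (iv) gives $\int_0^T\langle H,\bw_*\cdot\nabla Q\rangle\to0$. Part (ii) and Lemma~\ref{lem:energy} then yield
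\[
e_*\int_0^T\!\!\int_{\Gamma_t}|\bk|^2=\lim\Big|\int_0^T\langle H,(\bB-\bw_*)\cdot\nabla Q\rangle\Big|\le C\Big(\int_0^1(1-W)^2ds\Big)^{1/2},
\]
where the last constant does not depend on $W$. The right-hand side can be made arbitrarily small. Hence $\bk\equiv0$.\hfill$\Box$

\appendix
\section{Topological lower bounds}

We use two standard facts, for which see \cite{Can}. First, $\dist^2(Q,\cN)\le Cf_B(Q)$. Second, a non-contractible loop in $\cN$ has length at least $2\pi k$. By projection, a non-contractible loop within distance $1/\ell$ of $\cN$ has length at least $2\pi k(1-C/\ell)$. We write $d=\dist(q,\cN)$.

We also use the growth lemma for discs of Jerrard \cite{Jer} and Sandier \cite{San}; see \cite[Theorem 4.2]{SSb}. A finite family of disjoint closed discs can be continued to families of disjoint closed discs, indexed by $\lambda\ge1$, with increasing unions and with total radius $\lambda$ times the initial one. Apart from finitely many values of $\lambda$, at which discs merge, all discs are dilated about their centres proportionally to $\lambda$.

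\begin{lemma}\label{lem:balls}
Let $U$ be a disc, an annulus or a flat cylinder, whose boundary circles have radii bounded below. Let $q$ be smooth on $\overline U$, with energy at most $\ell^2$ and with $d<1/(2\ell)$ on $\partial U$. Let $\eps\ell^5\le r_1\le\eps^{1/2}$. Then $\{d\ge1/\ell\}$ is covered by finitely many disjoint closed discs of total radius at most $r_1$, each of which meets $\{d\ge1/(2\ell)\}$. Any of these discs that lies in $U$ and has non-contractible boundary values carries energy at least $\frac{e_*}2\log\frac{r_1}{\eps\ell^5}$.
\end{lemma}
\begin{proof}
We have $\int d\,|\nabla d|\le C\eps\ell^2$. By the coarea formula, some regular level of $d$ between $1/(2\ell)$ and $1/\ell$ has length at most $\eps\ell^5$. Its components are small closed curves, which together enclose $\{d\ge1/\ell\}$. Cover each by a disc whose radius is its length. Merge overlapping discs, and grow the family by the factor $r_1/(\eps\ell^5)$.

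A final disc with non-contractible boundary values contains such a disc at every earlier stage. A non-contractible circle of radius $r$ on which $d\le1/\ell$ carries energy at least $e_*/(2r)$. Integrating along the growth gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cyl}]
Suppose that the energy is less than $e_*\ell/8$. Attach collars of width $2\eps^{1/2}$, in which $q$ is constant in the normal direction. This adds $O(1)$ to the energy. Mollify, discard half of each collar, and apply Lemma~\ref{lem:balls} with $r_1=\eps^{2/3}$. All the discs lie inside the enlarged domain. Since the two boundary classes differ, one of the discs has non-contractible boundary values. The energy is therefore at least $(\frac16-o(1))e_*\ell$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:centre}]
If the energy exceeds $\ell^{5/4}$, then $X\ge2e_*$ and all the claims are trivial. So assume that it does not. The claims are stable under $H^1$ convergence, which along a subsequence implies uniform convergence on almost every circle $|y|=\rho$. We may therefore assume that $q$ is smooth, and that it is a non-contractible loop in $\mathcal U$ for a set of radii in $(R/2,R)$ of measure at least $R/9$.

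Choose a tame circle with radius in $(5R/2,3R)$. Apply Lemma~\ref{lem:balls} inside it, with $r_1=\eps\exp\sqrt\ell$. Let $\mathcal P$ be the set of centres of those discs that meet $\{|y|\le2R\}$ and have non-contractible boundary values. Then $n:=\#\mathcal P\le C\ell^{3/4}$. A circle in $\{|y|\le2R\}$ that misses all the discs is non-contractible exactly when it encloses an odd number of points of $\mathcal P$. Since $nr_0+r_1=o(1)$, there is a non-contractible circle $|y|=\rho<R$ that misses the discs and lies at distance more than $r_0$ from $\mathcal P$.

Call \emph{$r$-clusters} the classes of the equivalence relation on $\mathcal P$ generated by $|y-y'|\le r$. Some $r_0$-cluster inside the last circle has an odd number of points. An odd cluster contains an odd $r$-cluster for every smaller $r$. Hence there is $\bar y\in\mathcal P$, with $|\bar y|<R$, whose $r$-cluster is odd for all $r\le r_0$.

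The partition into clusters changes for at most $n$ values of $r$. If none of them lies in $[r/n,r]$, the $r$-cluster of $\bar y$ consists exactly of the points of $\mathcal P$ within distance $r$ of $\bar y$. Also, the radii of the circles about $\bar y$ that meet a disc have total length at most $2r_1$. Therefore
\begin{equation}\label{eq:length}
\oint_{|y-\bar y|=r}|\mathbf e_\vartheta\cdot\nabla_yq|\ge2\pi k(1-C/\ell)
\end{equation}
for all $r\in(\eps,r_0)$ outside a set on which $\int dr/r\le n\log n+\sqrt\ell+2=o(\ell)$. Inserting this into \eqref{eq:N} gives $0\le N\le X+o(1)$. This proves the first two claims.

Next, \eqref{eq:length} and the Cauchy--Schwarz inequality give
\[
\frac1{2\ell}\int_\DD\big(\|g\|_{L^\infty}\pm g(s)\big)|\nabla_yq|^2\ge e_*\|g\|_{L^\infty}-o(1).
\]
Since $\frac1{2\ell}\int|\nabla_yq|^2\le e_*+X$, we obtain $\big|\frac1{2\ell}\int g(s)|\nabla_yq|^2\big|\le\|g\|_{L^\infty}|X|+o(1)$. By \eqref{eq:weight}, this proves \eqref{eq:Psi} for constant $\phi$. In general we replace $\phi$ by $\phi(\bar y)$. The error is admissible, because $|\phi-\phi(\bar y)|\le r_0\|\nabla\phi\|_{L^\infty}$ where $|y-\bar y|<r_0$, and the energy outside this disc is at most $\ell N$.
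\end{proof}

\begin{lemma}\label{lem:shell}
Let $0<\rho_0<R$, and let $q$ be an $H^1$ map on $\{\rho_0<|y|<R\}\times Z$ with $\int(e'+|\partial_zq|^2)=o(\ell)$. Assume that, over each component of $Z$, the measure of the essential circles $(\rho,z)$ is bounded below independently of $\eps$. Then, for all $\rho$ outside a set of measure $o(1)$,
\[
|\{z:\text{the circle }(\rho,z)\text{ is not essential}\}|\le C\ell\eps^{1/2}.
\]
\end{lemma}
\begin{proof}
We work over one component of $Z$ and disregard null sets. Call $\rho$ \emph{light} if the energy on the torus $\{|y|=\rho\}\times Z$ is less than $e_*\ell/8$. The other radii have measure $o(1)$. On a light torus, the circles that are not tame have measure at most $C\ell\eps^{1/2}$. By Lemma~\ref{lem:cyl}, the tame ones all have the same homotopy class.

Given two light radii, there is a $z$ for which both circles are tame and the annulus between them has energy less than $e_*\ell/8$. By Lemma~\ref{lem:cyl} again, all light radii have the same class. The lower bound on the measure of the essential circles shows that this class is the nontrivial one.
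\end{proof}

\end{document}
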